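\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
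\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert #1\rVert_2}

\title[Rapid decay and quasi-isometries]{Rapid decay and quasi-isometries:\\ Discretisation and Stallings--Bieri groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the rapid decay property is not a quasi-isometry invariant of finitely generated groups. For every $n$ we find two groups of type $\rF_n$ with isomorphic Cayley graphs, exactly one of which has rapid decay. It follows that rapid decay need not pass from a locally compact group to its uniform lattices. The examples lie in a class where discretising quasi-actions on hyperbolic groups reduces rapid decay to a question about finite subgroups. We also give torsion-free examples.
\end{abstract}
\maketitle

\section{Introduction}

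An analytic property of a group may or may not be visible in its large-scale geometry: amenability is, whereas property (T) and the Haagerup property are not \cite{DK18,Car14}. A finitely generated group $G$ has the \emph{rapid decay property}, or \emph{RD}, if there is a polynomial $P$ such that
\[\norm{f*\phi}\leq P(r)\norm{f}\norm{\phi}\]
for all $\phi\in\ell^2(G)$ and all $f$ supported in the ball of radius $r$. Our main result is that this property cannot be read off from the Cayley graph:

\begin{thmAlph}[Corollary \ref{cor:main}]\label{thm:A}
For every $n\geq 1$ there are groups $\Gamma$ and $\Lambda$ of type $\rF_n$, with isomorphic Cayley graphs for suitable finite generating sets, such that $\Gamma$ has RD and $\Lambda$ does not. In particular, RD is not a quasi-isometry invariant of finitely presented groups.
\end{thmAlph}

Rapid decay was discovered for free groups by Haagerup \cite{Haa79} and developed in general by Jolissaint \cite{Jol90}. It is an ingredient in Lafforgue's work on the Baum--Connes conjecture \cite{Laf02}. It holds for hyperbolic groups \cite{Har88}, cocompactly cubulated groups \cite{CR05} and mapping class groups \cite{BM11}, in each case because of the shape of triangles. An amenable group has RD precisely when it has polynomial growth \cite{Jol90}, so RD is a quasi-isometry invariant among amenable groups. Theorem \ref{thm:A} gives a negative answer to the following well-known question, which to our knowledge was open. We refer to \cite{Cha17,Sap15} for surveys of RD and its open problems.

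\begin{ques}\label{ques:qi}
Does a finitely generated group quasi-isometric to a finitely generated group with RD also have RD?
\end{ques}

For non-discrete groups the answer was known to be negative, because RD forces unimodularity \cite{JS96}. For example, $\SL_2(\bbR)$ has RD and its cocompact upper triangular subgroup does not; see \cite{CPS07}. This obstruction says nothing about discrete groups.

\subsection*{Rapid decay and uniform lattices}
Jolissaint showed that RD passes from a uniform lattice to the ambient locally compact group \cite{Jol90}. Valette conjectured that uniform lattices in semisimple groups have RD \cite{Val02}, and some higher rank cases are proved in \cite{RRS98,Laf00,Cha03}. Semisimple Lie groups themselves have RD \cite{CPS07}, so for them the conjecture would follow from a converse to Jolissaint's theorem. We show that there is no such converse in general.

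\begin{thmAlph}[Corollary \ref{cor:lattice}]\label{thm:B}
There is a compactly generated totally disconnected locally compact group that has RD and contains a finitely presented uniform lattice without RD.
\end{thmAlph}

\noindent The group in Theorem \ref{thm:B} is not semisimple, and Valette's conjecture itself is not affected.

\subsection*{Discretisable quasi-actions and finite subgroups}
Theorem \ref{thm:C} below draws on Margolis's study of groups quasi-isometric to products of hyperbolic spaces \cite{Mar22}. Such a group virtually quasi-acts on every factor, and Margolis attaches a locally compact group, the \emph{topological completion}, to each of these quasi-actions. In most cases the completion is totally disconnected, and the quasi-action is \emph{discretisable}: it can be replaced by an action on a locally finite graph. The vertex stabilisers of this action are commensurated subgroups, called \emph{coarse stabilisers}.

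We apply this idea to groups that occupy only part of a product. A point stabiliser for the action on the product of graphs is an intersection of coarse stabilisers, one from each factor. These intersections turn out to decide whether RD holds.

\begin{defn*}
For a group $\Lambda$ with a finite generating set, let $\tau_\Lambda(r)$ be the largest order of a subgroup of $\Lambda$ contained in the ball of radius $r$.
\end{defn*}

\newcommand{\criterion}{Let $H_1,\dots,H_m$ be non-elementary hyperbolic groups, none of which has boundary a sphere. Let $\Lambda$ be a finitely generated group with a cobounded quasi-action on each $H_i$, and suppose the quasi-orbit map $\Lambda\to H_1\times\dots\times H_m$ is a quasi-isometric embedding. Then $\Lambda$ has RD if and only if $\tau_\Lambda$ is bounded by a polynomial.}
\begin{thmAlph}[Theorem \ref{thm:criterion}]\label{thm:C}
\criterion
\end{thmAlph}

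The stabilisers have bounded order if $\Lambda$ is coarsely dense in the product, and also if it has discrete image in the automorphism group of every graph (Remark \ref{rem:where}). So a counterexample to Question \ref{ques:qi} in this setting needs a proper subspace of the product and a non-discrete completion. A subspace of codimension one is enough.

\subsection*{Groups quasi-isometric to Stallings--Bieri groups}
Let $F$ be a free group of rank $q\geq 2$, and let $m\geq 2$. The \emph{Stallings--Bieri group} $\Gamma_{m,q}$ is the kernel of the homomorphism $F^m\to\bbZ$ sending every basis element of every factor to $1$. It is of type $\rF_{m-1}$ \cite{Sta63,Bie76,BB97}, and it has RD.

\newcommand{\mainthm}{Let $m\geq 2$ and let $q\geq m-1$ be a prime power. Then $\Gamma_{m,q}$ shares a Cayley graph with a group that contains the lamplighter group $\bbF_q\wr\bbZ$.}
\begin{thmAlph}[Theorem \ref{thm:SB}]\label{thm:D}
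\mainthm
\end{thmAlph}

\noindent This applies in particular to Stallings's finitely presented group $\Gamma_{3,2}$. The lamplighter group has exponentially large finite subgroups, so Theorem \ref{thm:D} implies Theorem \ref{thm:A}.

Here is a sketch of the construction. The Cayley tree of $F$ is the universal cover of a Diestel--Leader graph \cite{DL01}, which is built from two trees, one branching upwards and one downwards. Thus $F^m$ gives rise to $2m$ trees, arranged in $m$ pairs. We regroup them: one arithmetic group translates the $m$ upward trees, and another translates the $m$ downward trees. By the product formula, the resulting action preserves the sum of the heights. Lifting it to the Cayley trees gives a group $\Lambda$ acting simply transitively on $\Gamma_{m,q}\subseteq F^m$, with non-discrete completion in every factor. The first arithmetic group preserves a subtree of each Diestel--Leader graph, so it lifts isomorphically to $\Lambda$.

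Several ingredients are known. The arithmetic groups are the analogues of Baumslag's metabelian group \cite{Bau72} that Bartholdi--Neuhauser--Woess realised as lattices on horocyclic products of trees \cite{BNW08}. Caprace--Monod obtained new lattices in direct products by lifting one factor to a universal covering tree \cite[\S 6]{CM09}. Other pairs of dissimilar groups with a common Cayley graph are due to Dyubina \cite{Dyu00} and, using irreducible lattices, to Burger--Mozes \cite{BM00} and Le Boudec \cite{LeB20}.

\subsection*{Torsion-free groups}
By Theorem \ref{thm:C}, torsion is unavoidable in examples of the above kind. It can be avoided by adding a Euclidean factor on which the group acts by irrational rotations, as in the work of Leary--Minasyan \cite{LM21}.

\newcommand{\tfthm}{There is a finitely generated torsion-free group without RD that is quasi-isometric to $\bbZ^4\times\Gamma_{2,5}$. The latter group is torsion-free and has RD.}
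\begin{thmAlph}[Theorem \ref{thm:tf}]\label{thm:E}
\tfthm
\end{thmAlph}

We do not know whether Question \ref{ques:qi} has a negative answer for groups of type $\rF_\infty$, or for groups that are both torsion-free and finitely presented.

\subsection*{Outline}
Section \ref{sec:prelim} collects background on quasi-actions and rapid decay. Theorem \ref{thm:C} is proved in Section \ref{sec:criterion}. In Section \ref{sec:lifting} we construct vertex-transitive groups of automorphisms of a Cayley graph of $\Gamma_{m,q}$ from arithmetic data. In Section \ref{sec:SB} we choose the data and deduce Theorems \ref{thm:A}, \ref{thm:B}, \ref{thm:D} and \ref{thm:E}.

\section{Preliminaries}\label{sec:prelim}

Graphs are simplicial and carry the path metric, and groups act on them by automorphisms. Cayley graphs are unlabelled and are taken with respect to finite symmetric generating sets. We write $|g|$ for word length and $G_z$ for the stabiliser of $z$ in $G$.

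\subsection{Quasi-actions and topological completions}
A \emph{quasi-action} of $G$ on a metric space $Y$ is a family of quasi-isometries $y\mapsto g\cdot y$ with common constants, such that $d(g\cdot(k\cdot y),gk\cdot y)$ and $d(1\cdot y,y)$ are bounded independently of $g$, $k$ and $y$. It is \emph{cobounded} if a quasi-orbit $G\cdot y$ is coarsely dense. Quasi-actions on $Y$ and $Y'$ are \emph{quasi-conjugate} if there is a quasi-isometry $f:Y\to Y'$ for which $d(f(g\cdot y),g\cdot f(y))$ is bounded. A cobounded quasi-action is \emph{discretisable} if it is quasi-conjugate to an action on a connected locally finite graph.

\begin{thm}[{\cite[Corollary 5.10]{Mar22}}]\label{thm:disc}
Let $H$ be a non-elementary hyperbolic group whose boundary is not a sphere. Then all cobounded quasi-actions on $H$ are discretisable.
\end{thm}

\noindent For free groups, this is due to Mosher--Sageev--Whyte \cite{MSW03}.

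We need topological completions and coarse stabilisers only for a cobounded action of $G$ on a connected locally finite graph $Y$. In that case the closure of the image of $G$ in $\Aut(Y)$ is a topological completion, and any vertex stabiliser is a coarse stabiliser \cite[Example 3.4 and Proposition 4.5]{Mar22}. The reader may take these as definitions.

\subsection{Rapid decay}
The following is an equivalent form of the definition in the introduction, extended to locally compact groups. Integrals are taken with respect to a left Haar measure.

\begin{defn}
A compactly generated locally compact group $G$ has \emph{RD} if there is a polynomial $P$ such that
\[\langle f*\phi,\psi\rangle=\iint f(x)\phi(x^{-1}y)\psi(y)\,dx\,dy\leq P(r)\norm{f}\norm{\phi}\norm{\psi}\]
for all non-negative $f,\phi,\psi\in C_c(G)$ with $f$ supported in the ball of radius $r$.
\end{defn}

This does not depend on the compact generating set. We recall some standard facts.

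\begin{thm}[\cite{Haa79,Jol90}]\label{thm:jol}\leavevmode
\begin{enumerate}
\item Finite direct products of finitely generated free groups have RD.
\item If a finitely generated group has RD, so do its finitely generated subgroups.
\item A finitely generated amenable group with RD has polynomial growth.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:finite}
If a finitely generated group $\Lambda$ has RD, then $\tau_\Lambda$ is bounded by a polynomial.
\end{lem}
\begin{proof}
Let $A$ be a subgroup contained in the ball of radius $r$, and take $f=\phi=\psi=1_A$. Then $|A|^2\leq P(r)|A|^{3/2}$, so $|A|\leq P(r)^2$.
\end{proof}

We shall twice use the following consequence of the Cauchy--Schwarz inequality. If $\Omega$ is a $\sigma$-finite measure space and $A,B,C$ are non-negative measurable functions on $\Omega^2$, then
\begin{equation}\label{eqn:CS}
\int_{\Omega^3}A(x,y)B(y,z)C(x,z)\,dx\,dy\,dz\leq\norm{A}\norm{B}\norm{C}.
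\end{equation}
The last assertion of the next lemma is a special case of the theorem of Jolissaint mentioned in the introduction. We include the proof as it is short.

\begin{lem}\label{lem:lattice}
Let $L$ be a locally compact group acting on a connected locally finite graph $X$ with compact open vertex stabilisers. Suppose $\Gamma\leq L$ acts simply transitively on the vertices. Then $X$ is a Cayley graph of $\Gamma$, the group $L$ is compactly generated, and $\Gamma$ is a uniform lattice in $L$. If $\Gamma$ has RD, so does $L$.
\end{lem}
\begin{proof}
Fix a vertex $o$. The map $\gamma\mapsto\gamma o$ identifies $X$ with the Cayley graph of $\Gamma$ for the set $\{\gamma\mid d(o,\gamma o)=1\}$. As $L$ is the disjoint union of the compact open sets $\gamma L_o$, the subgroup $\Gamma$ is a uniform lattice. The compact set $\{x\in L\mid d(o,xo)\leq 1\}$ generates $L$, and the corresponding ball of radius $r\geq1$ is $\{x\mid d(o,xo)\leq r\}$.

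Normalise Haar measure so that $L_o$ has measure one. For $f\in C_c(L)$ and $k,k'\in L_o$, define a function on $\Gamma$ by $f_{k,k'}(\gamma)=f(k^{-1}\gamma k')$. If $f$ is supported in the ball of radius $r$, so is $f_{k,k'}$. By left invariance,
\[\iint\norm{f_{k,k'}}^2\,dk\,dk'=\norm{f}^2.\]
In the integral defining $\langle f*\phi,\psi\rangle$, replace $(x,y)$ by $(k^{-1}x,k^{-1}y)$ and average over $k\in L_o$. Writing $x=\gamma k'$ and $y=\gamma'k''$ gives
\[\langle f*\phi,\psi\rangle=\int_{L_o^3}\langle f_{k,k'}*\phi_{k',k''},\psi_{k,k''}\rangle\,dk\,dk'\,dk''.\]
Now apply RD for $\Gamma$ to the integrand, followed by (\ref{eqn:CS}).
\end{proof}

\section{Discretisable quasi-actions and rapid decay}\label{sec:criterion}

In this section we prove the following criterion.

\begin{thm}\label{thm:criterion}
\criterion
\end{thm}

We first treat genuine actions. Let $Y_1,\dots,Y_m$ be connected hyperbolic graphs of bounded valence, each with an action of a finitely generated group $\Lambda$. Let $Z$ be the product of their vertex sets, with the supremum metric and the diagonal action, and fix $o\in Z$.

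\begin{prop}\label{prop:stab}
Suppose there is a polynomial $M$ such that $|\Lambda_z|\leq M(\rho)$ whenever $z\in Z$ and $d(o,z)\leq\rho$. Then $\Lambda$ has RD.
\end{prop}

The proof sorts triangles according to their centres. This method is due to Ramagge--Robertson--Steger and Lafforgue \cite{RRS98,Laf00}; see also \cite{Cha03,CR05,Sap15}. We keep track of the orders of stabilisers instead of assuming that they are bounded.

\begin{lem}\label{lem:intervals}
There are a constant $D$, a polynomial $N$ and subsets $I(x,y)\subseteq Z$ such that the following hold for all $x,y,z\in Z$, $g\in\Lambda$ and $\rho\geq0$:
\begin{enumerate}
\item $gI(x,y)=I(gx,gy)$;
\item $I(x,y)\cap I(y,z)\cap I(x,z)$ is non-empty;
\item each point of $I(x,y)$ is within $d(x,y)+D$ of both $x$ and $y$;
\item at most $N(\rho)$ points of $I(x,y)$ are within $\rho$ of $x$.
\end{enumerate}
\end{lem}
\begin{proof}
By taking products, it is enough to treat $m=1$. Suppose geodesic triangles in $Y_1$ are $\delta$-slim, and put $D=\delta+1$. Let $I(x,y)$ be the set of vertices within $D$ of some geodesic from $x$ to $y$. Then (1) and (3) are clear. Each side of a geodesic triangle contains a point within $\delta$ of both other sides, which gives (2).

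For (4), fix one geodesic from $x$ to $y$. Every other one lies in its $\delta$-neighbourhood. Hence the points being counted lie within $D+\delta$ of an initial segment of the fixed geodesic of length at most $\rho+D+\delta$. As the valence is bounded, their number is at most linear in $\rho+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Choose $C$ with $d(o,go)\leq C|g|$ for all $g\in\Lambda$. Given $r$, put $\rho=Cr+D$ and
\[J(x,y)=\{c\in I(x,y)\mid d(x,c)\leq\rho\}.\]
Let $\cZ$ be a subset of the ball of radius $\rho$ about $o$ containing exactly one point from each $\Lambda$-orbit that meets this ball. For finitely supported $\phi:\Lambda\to[0,\infty)$ and $z\in\cZ$, define $\phi_z:\Lambda^2\to[0,\infty)$ by
\[\phi_z(\alpha,\beta)=\begin{cases}\phi(\alpha^{-1}\beta)&\text{if $z\in J(\alpha o,\beta o)$,}\\0&\text{otherwise.}\end{cases}\]
For fixed $g\in\Lambda$, we have $z\in J(\alpha o,\alpha go)$ exactly when $\alpha^{-1}z\in J(o,go)$. The number of such $\alpha$ is $|\Lambda_z|\cdot|\Lambda z\cap J(o,go)|$. The orbits $\Lambda z$ for $z\in\cZ$ are disjoint, so
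\begin{equation}\label{eqn:count}
\sum_{z\in\cZ}\norm{\phi_z}^2\leq M(\rho)N(\rho)\norm{\phi}^2.
\end{equation}

Let $f,\phi,\psi$ be non-negative and finitely supported, with $f$ supported in the ball of radius $r$. Suppose $g,k\in\Lambda$ and $f(g)\neq0$. By parts (2) and (3) of Lemma \ref{lem:intervals}, there is a point
\[c\in J(o,go)\cap J(go,gko)\cap J(o,gko).\]
Choose $\alpha\in\Lambda$ such that $z=\alpha c$ lies in $\cZ$, and put $\beta=\alpha g$ and $\gamma=\alpha gk$. Then
\[f(g)\phi(k)\psi(gk)=f_z(\alpha,\beta)\phi_z(\beta,\gamma)\psi_z(\alpha,\gamma).\]
The triple $(\alpha,\beta,\gamma)$ determines $(g,k)$. Summing over $(g,k)$ and using (\ref{eqn:CS}) and (\ref{eqn:count}), we obtain
\begin{align*}
\langle f*\phi,\psi\rangle
&\leq\sum_{z\in\cZ}\sum_{\alpha,\beta,\gamma}f_z(\alpha,\beta)\phi_z(\beta,\gamma)\psi_z(\alpha,\gamma)\\
&\leq\sum_{z\in\cZ}\norm{f_z}\norm{\phi_z}\norm{\psi_z}
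\leq\big(M(\rho)N(\rho)\big)^{3/2}\norm{f}\norm{\phi}\norm{\psi}.
\end{align*}
Since $\rho=Cr+D$, this proves RD.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
One direction is Lemma \ref{lem:finite}. For the other, Theorem \ref{thm:disc} quasi-conjugates the quasi-action on $H_i$ to an action on a connected locally finite graph $Y_i$. This graph is quasi-isometric to $H_i$, hence hyperbolic. The action is cobounded, so it has finitely many vertex orbits and $Y_i$ has bounded valence.

Form $Z$ as above. The quasi-conjugacies are coarsely equivariant, so the orbit map $\Lambda\to Z$ is a quasi-isometric embedding. Choose $C'$ such that $|g|\leq C'(d(o,go)+1)$ for all $g\in\Lambda$. If $d(o,z)\leq\rho$ and $g\in\Lambda_z$, then $d(o,go)\leq2\rho$. Therefore
\[|\Lambda_z|\leq\tau_\Lambda\big(C'(2\rho+1)\big).\]
If $\tau_\Lambda$ is bounded by a polynomial, Proposition \ref{prop:stab} shows that $\Lambda$ has RD.
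\end{proof}

\begin{rem}\label{rem:where}
In the preceding proof, the finite groups $\Lambda_z$ have bounded order if $\Lambda$ acts coboundedly on $Z$, since there are then finitely many orbits. The same holds if the image of $\Lambda$ in every $\Aut(Y_i)$ is discrete. Indeed, the vertex stabilisers in these images then have bounded order, and the kernel of the action on $Z$ is finite. In both cases $\Lambda$ has RD.
\end{rem}

\begin{rem}
Discretisability is essential, as Theorem \ref{thm:criterion} fails for surface groups. A torsion-free finite index subgroup of $\SL_2(\bbZ[\sqrt2])$ acts coboundedly on each factor of $\bbH^2\times\bbH^2$, and its orbit map is a quasi-isometric embedding \cite{LMR00}. It contains a polycyclic subgroup of exponential growth, so it does not have RD.
\end{rem}

\section{Groups acting on level sets in products of trees}\label{sec:lifting}

In this section we describe a Cayley graph $X$ of $\Gamma_{m,q}$ and a locally compact group $L$ acting on it. We then construct further vertex-transitive subgroups of $L$ in Proposition \ref{prop:lift}. Throughout, $m\geq2$ and $q\geq2$ are fixed.

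\subsection{The level graph}
Let $T$ be the Cayley tree of the free group $F$ of rank $q$, and let $h:F\to\bbZ$ be the homomorphism sending each basis element to $1$. We call $h$ the \emph{height}. Each vertex of $T$ has $q$ \emph{upper} neighbours, whose height is larger by one, and $q$ \emph{lower} neighbours.

Let $\Aut_h(T)$ be the closed subgroup of $\Aut(T)$ consisting of those $g$ for which $h\circ g-h$ is a constant $\chi(g)$. The map $\chi:\Aut_h(T)\to\bbZ$ is a continuous homomorphism extending $h$. Define
\[L=\Big\{(g_1,\dots,g_m)\in\Aut_h(T)^m\;\Big|\;\sum_{i=1}^m\chi(g_i)=0\Big\}.\]
This is a totally disconnected locally compact group containing $\Gamma_{m,q}$.

\begin{defn}
The \emph{level graph} $X$ has as vertices the $m$-tuples of vertices of $T$ whose heights sum to zero. Two tuples are adjacent if one is obtained from the other by replacing one coordinate with an upper neighbour and a different coordinate with a lower neighbour. We write $o=(1,\dots,1)$.
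\end{defn}

The graph $X$ is locally finite, and $L$ acts on it with compact open vertex stabilisers. Its vertex set is $\Gamma_{m,q}$, on which $\Gamma_{m,q}$ acts simply transitively.

\begin{lem}\label{lem:connected}
The graph $X$ is connected, and its vertex set is quasi-isometrically embedded in $F^m$.
\end{lem}
\begin{proof}
Let $S\subseteq\Gamma_{m,q}$ be the set of neighbours of $o$, and fix a basis element $a\in F$. For $i\neq j$, let $\sigma_{ij}:F\to\Gamma_{m,q}$ be the homomorphism that places $w$ in coordinate $i$ and $a^{-h(w)}$ in coordinate $j$. It sends basis elements into $S$.

Let $\gamma=(w_1,\dots,w_m)\in\Gamma_{m,q}$ and put $w=w_ma^{-h(w_m)}$. Since $h(w)=0$ and $\sum_i h(w_i)=0$, we have
\[\gamma=\sigma_{m1}(w)\,\sigma_{1m}(w_1)\cdots\sigma_{m-1,m}(w_{m-1}).\]
Thus $\gamma$ is joined to $o$ by a path of length at most $2\sum_i|w_i|$. Conversely, crossing an edge of $X$ changes $\sum_i|w_i|$ by at most two.
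\end{proof}

\subsection{Covering a Diestel--Leader graph}
Let $K$ be a non-archimedean local field with valuation $v:K^\times\to\bbZ$, valuation ring $\cO$ and residue field of order $q$. Let $G_K$ be the group of maps
\[K^2\to K^2,\qquad(z,w)\mapsto(uz+a,\;u^{-1}w+b),\]
where $a,b\in K$ and $u\in K^\times$. We denote this map by $(a,b,u)$. Let $P_K\leq G_K$ be the subgroup defined by $b=0$, which is the stabiliser of $K\times\{0\}$. The next lemma is our source of non-discrete completions.

For $n\in\bbZ$, put $B_n=\{a\in K\mid v(a)\geq n\}$, where $v(0)=\infty$. A \emph{box of height $n$} is a set of the form
\[(a+B_n)\times(b+B_{-n})\subseteq K^2.\]
Let $D_K$ be the graph whose vertices are the boxes, two boxes being adjacent if they intersect and their heights differ by one. This is the Diestel--Leader graph $\mathrm{DL}(q,q)$. The group $G_K$ acts on $D_K$, and $(a,b,u)$ adds $v(u)$ to all heights. The action is faithful, because each point of $K^2$ is the intersection of the boxes containing it.

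\begin{lem}\label{lem:cover}
There is a height-preserving covering map $\pi:T\to D_K$ with $\pi(1)=\cO\times\cO$. Let $N_K$ be its deck group, and let $\hat G_K\leq\Aut(T)$ be the group of all lifts of elements of $G_K$, so that there is an exact sequence
\[1\to N_K\to\hat G_K\to G_K\to1.\]
Then:
\begin{enumerate}
\item $\hat G_K\leq\Aut_h(T)$, and every lift $g$ of $(a,b,u)$ satisfies $\chi(g)=v(u)$;
\item there is a homomorphism $s:P_K\to\hat G_K$ such that $s(g)$ is a lift of $g$ for all $g\in P_K$.
\end{enumerate}
\end{lem}
\begin{proof}
The boxes containing a point $(a,b)$ form a line $\ell_{a,b}$ in $D_K$. The lines $\ell_{a,b}$ and $\ell_{a',b}$ coincide at all sufficiently low heights, while $\ell_{a',b}$ and $\ell_{a',b'}$ coincide at all sufficiently large heights. Hence $D_K$ is connected.

An upper neighbour of $(a+B_n)\times(b+B_{-n})$ is obtained by choosing one of the $q$ cosets of $B_{n+1}$ in the first factor and enlarging the second factor to $b+B_{-n-1}$. So each box has $q$ upper neighbours, and likewise $q$ lower neighbours. The same is true in the universal cover of $D_K$, with the pulled back height. Working outwards from a lift of $\cO\times\cO$, we identify this cover with $T$ so that heights agree. This defines $\pi$, and (1) follows because $\pi$ preserves height.

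Let $D^+$ be the subgraph of $D_K$ spanned by the boxes that meet $K\times\{0\}$. It is $P_K$-invariant. It is connected, since its vertices lie on the lines $\ell_{a,0}$, any two of which meet. A vertex $(a+B_n)\times B_{-n}$ of $D^+$ has just one lower neighbour in $D^+$, namely $(a+B_{n-1})\times B_{1-n}$. A highest vertex of an embedded cycle would have two, so $D^+$ is a tree.

Consequently each component of $\pi^{-1}(D^+)$ maps isomorphically to $D^+$, and $N_K$ permutes these components simply transitively. Fix one component $T^+$. Each $g\in P_K$ has a unique lift $s(g)$ preserving $T^+$. By uniqueness, $s$ is a homomorphism.
\end{proof}

\subsection{Lifting arithmetic groups}
Let $K_1,\dots,K_m$ be non-archimedean local fields with residue fields of order $q$, valuations $v_i$ and valuation rings $\cO_i$. Let $R$ be a ring with a given embedding in each $K_i$, and let $U$ be a subgroup of $R^\times$. Define
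\[Q=(R\times R)\rtimes U,\qquad\text{where }u\cdot(a,b)=(ua,u^{-1}b).\]

\begin{prop}\label{prop:lift}
Let $\epsilon_i\in K_i^\times$ for $1\leq i\leq m$, and suppose that:
\begin{enumerate}[(a)]
\item $u\mapsto(v_1(u),\dots,v_m(u))$ is an isomorphism from $U$ onto $\{(n_i)\in\bbZ^m\mid\sum_in_i=0\}$;
\item the map $\kappa:R\to\prod_iK_i/\cO_i$ given by $a\mapsto(\epsilon_ia+\cO_i)_i$ is surjective.
\end{enumerate}
Then there are a subgroup $\Lambda\leq L$ and an epimorphism $p:\Lambda\to Q$ such that:
\begin{enumerate}
\item $\ker(p)$ is a direct product of $m$ free groups;
\item $\Lambda$ acts transitively on the vertices of $X$;
\item $p$ maps $\Lambda_o$ isomorphically onto $\ker(\kappa)\times\ker(\kappa)\leq R\times R$;
\item $\Lambda$ contains a subgroup isomorphic to $R\rtimes U$, where $U$ acts by multiplication.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:cover} to each $K_i$, and denote the resulting objects by $D_i$, $\pi_i$, $N_i$ and $s_i$. The formula
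\[\theta_i(a,b,u)=(\epsilon_ia,\epsilon_ib,u)\]
defines an injective homomorphism $\theta_i:Q\to G_{K_i}$. Let $\Lambda$ be the group of tuples $(g_1,\dots,g_m)$ for which there is some $g\in Q$ such that $g_i$ is a lift of $\theta_i(g)$ for every $i$. The element $g$ is unique, and we set $p(g_1,\dots,g_m)=g$. By (a) and Lemma \ref{lem:cover}(1), $\Lambda$ is a subgroup of $L$.

The map $p$ is an epimorphism with kernel $N=N_1\times\dots\times N_m$. Each $N_i$ is the fundamental group of a graph, which proves (1).

Let $\overline X$ be the set of tuples of boxes, one from each $D_i$, whose heights sum to zero. The group $Q$ acts on $\overline X$ through the maps $\theta_i$. Let $\overline o=(\cO_i\times\cO_i)_i$. By (a), an element of $U$ takes any given tuple to one in which every height is zero. The tuples of the latter kind form the set $\prod_i(K_i/\cO_i)^2$, on which $R\times R$ acts transitively by (b). Thus $Q$ is transitive on $\overline X$. Moreover, $(a,b,u)$ fixes $\overline o$ if and only if all $v_i(u)$ vanish and $a,b\in\ker(\kappa)$. By (a), this gives
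\[Q_{\overline o}=\ker(\kappa)\times\ker(\kappa).\]

The map $\pi_1\times\dots\times\pi_m$ sends the vertex set of $X$ onto $\overline X$, takes $o$ to $\overline o$, and is $p$-equivariant. The group $N$ acts simply transitively on each of its fibres. It follows that $\Lambda$ is transitive on the vertices of $X$, and that each element of $Q_{\overline o}$ has exactly one preimage fixing $o$. This proves (2) and (3).

Finally, $\theta_i$ maps the subgroup $(R\times\{0\})\rtimes U$ of $Q$ into $P_{K_i}$. On this subgroup,
\[g\mapsto\big(s_1(\theta_1(g)),\dots,s_m(\theta_m(g))\big)\]
is a homomorphism to $\Lambda$ whose composition with $p$ is the identity. This proves (4).
\end{proof}

\section{Groups quasi-isometric to Stallings--Bieri groups}\label{sec:SB}

We now apply Proposition \ref{prop:lift}, first to a function field and then to a number field. The first application gives the following.

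\begin{thm}\label{thm:SB}
\mainthm
\end{thm}

\subsection{Proof of Theorem \ref{thm:SB}}
Choose distinct elements $\lambda_1,\dots,\lambda_{m-1}\in\bbF_q$, and put $y_i=x-\lambda_i\in\bbF_q(x)$. For $i<m$, let $v_i$ be the order of vanishing at $\lambda_i$, and let $v_m=-\deg$. The corresponding completions of $\bbF_q(x)$ are
\[K_i=\bbF_q((y_i))\quad\text{for }i<m,\qquad K_m=\bbF_q((x^{-1})).\]
Each has residue field $\bbF_q$. Set
\[R=\bbF_q[x,y_1^{-1},\dots,y_{m-1}^{-1}],\qquad U=\langle y_1,\dots,y_{m-1}\rangle\leq R^\times,\]
and take $\epsilon_i=1$ for $i<m$ and $\epsilon_m=x$.

\begin{lem}\label{lem:data}
Condition (a) of Proposition \ref{prop:lift} holds, and $\kappa$ is bijective.
\end{lem}
\begin{proof}
The valuation vector of $y_i$ is $e_i-e_m$, where $e_1,\dots,e_m$ is the standard basis of $\bbZ^m$. These $m-1$ vectors form a basis of the subgroup of vectors with coordinate sum zero. This proves (a).

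Partial fractions give a decomposition $R=R_1\oplus\dots\oplus R_m$, where $R_i=y_i^{-1}\bbF_q[y_i^{-1}]$ for $i<m$ and $R_m=\bbF_q[x]$. For every $i$ we have $K_i=\epsilon_iR_i\oplus\cO_i$. If $j\neq i$, then $\epsilon_iR_j\subseteq\cO_i$. Indeed, for $i<m$ the elements of $R_j$ have no pole at $\lambda_i$, and for $i=m$ the non-zero elements of $R_j$ have degree at most $-1$. Hence $\kappa$ is the direct sum of the bijections $R_i\to K_i/\cO_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SB}]
By Lemma \ref{lem:data} and Proposition \ref{prop:lift}, there is a subgroup $\Lambda\leq L$ that acts simply transitively on the vertices of $X$ and contains $R\rtimes U$. By Lemmas \ref{lem:connected} and \ref{lem:lattice}, $X$ is a Cayley graph of both $\Lambda$ and $\Gamma_{m,q}$. The subgroup $\bbF_q[y_1,y_1^{-1}]\rtimes\langle y_1\rangle$ of $R\rtimes U$ is isomorphic to $\bbF_q\wr\bbZ$.
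\end{proof}

\subsection{Consequences of Theorem \ref{thm:SB}}

\begin{cor}\label{cor:main}
For every $n\geq1$ there are groups $\Gamma$ and $\Lambda$ of type $\rF_n$ with a common Cayley graph, such that $\Gamma$ has RD and $\Lambda$ does not.
\end{cor}
\begin{proof}
Take $m=n+1$ and a prime power $q\geq n$. Let $\Gamma=\Gamma_{m,q}$, and let $\Lambda$ be the group just constructed. The group $\Gamma$ is the Bestvina--Brady group of the join of $m$ sets of $q$ points. This join is $(m-2)$-connected, so $\Gamma$ is of type $\rF_n$ \cite{BB97}. Being of type $\rF_n$ is a quasi-isometry invariant \cite{Alo94}, so $\Lambda$ is also of type $\rF_n$.

Every vertex of $T$ occurs as the $i$th coordinate of a vertex of $X$. Hence both groups act vertex-transitively on each of the $m$ trees. By Lemma \ref{lem:connected}, both satisfy the hypotheses of Theorem \ref{thm:criterion} with $H_i=F$. As $\Gamma$ is torsion-free, it has RD. (This also follows from Theorem \ref{thm:jol}.)

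Write $t$ for the generator of $\bbZ$ in the subgroup $\bbF_q\wr\bbZ\leq\Lambda$. The elements
\[c_0\,t\,c_1\,t\cdots c_{r-1}\,t\cdot t^{-r},\qquad c_0,\dots,c_{r-1}\in\bbF_q,\]
form a subgroup of order $q^r$. Their word length in $\Lambda$ is at most $Cr$ for a constant $C$. Therefore $\tau_\Lambda(Cr)\geq q^r$, and $\Lambda$ does not have RD.
\end{proof}

\begin{cor}\label{cor:lattice}
There is a compactly generated totally disconnected locally compact group that has RD and contains a finitely presented uniform lattice without RD.
\end{cor}
\begin{proof}
Take $m=3$ and $q=2$. Lemma \ref{lem:lattice}, applied to $\Gamma_{3,2}$, shows that $L$ is compactly generated and has RD. The same lemma shows that $\Lambda$ is a uniform lattice in $L$. By the proof of Corollary \ref{cor:main}, $\Lambda$ is finitely presented and does not have RD.
\end{proof}

\begin{rem}
The two lattices are distinguished by their topological completions. The action of $\Gamma_{m,q}$ on each tree has completion $F$. On the other hand, $\epsilon_iR\cap\cO_i$ is infinite, and under $s_i$ the corresponding translations of the first coordinate act faithfully on $T$ with a common fixed vertex. So the closure of the image of $\Lambda$ in each $\Aut(T)$ is non-discrete; compare Remark \ref{rem:where}.
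\end{rem}

\subsection{Torsion-free groups}
Over a number field, the same construction gives an action on $X$ whose coarse stabiliser is free abelian rather than trivial.

\begin{thm}\label{thm:tf}
\tfthm
\end{thm}
\begin{proof}
Take $m=2$ and $q=5$. Let $K_1$ and $K_2$ be the completions of $\bbQ(\ri)$ at the primes $2+\ri$ and $2-\ri$. Both have residue field of order $5$. Set
\[R=\bbZ[\ri,\tfrac15],\qquad u=\frac{2+\ri}{2-\ri},\qquad U=\langle u\rangle,\qquad\epsilon_1=\epsilon_2=1.\]
The valuation vector of $u$ is $(1,-1)$, so condition (a) of Proposition \ref{prop:lift} holds. The map $\kappa$ is surjective by the Chinese remainder theorem, and its kernel is $\bbZ[\ri]$. Let $\Lambda$ and $p:\Lambda\to Q$ be given by Proposition \ref{prop:lift}. Both $Q$ and $\ker(p)$ are torsion-free, hence so is $\Lambda$.

Let $(a,b,u^k)\in Q$ act on $\bbC^2$ by $(z,w)\mapsto(u^kz+a,u^{-k}w+b)$. This action is isometric, because $u$ has complex absolute value one. Through $p$, we obtain a diagonal isometric action of $\Lambda$ on $\bbC^2\times X$. The group $\Lambda$ is vertex-transitive on the locally finite graph $X$, and its vertex stabiliser $\Lambda_o\cong\bbZ[\ri]^2$ acts on $\bbC^2$ as a lattice of translations. The diagonal action is therefore proper and cocompact. By the Milnor--Schwarz lemma, $\Lambda$ is finitely generated and quasi-isometric to $\bbC^2\times X$, hence to $\bbZ^4\times\Gamma_{2,5}$.

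The group $\bbZ^4\times\Gamma_{2,5}$ is a finitely generated subgroup of a direct product of free groups. It is thus torsion-free, and it has RD by Theorem \ref{thm:jol}.

The group $\Lambda$ contains $R\rtimes U$. Let $W$ be the metabelian subgroup generated by $1\in R$ and $u\in U$. Since $v_1(u)=1$, the $2^r$ elements $\sum_{j=0}^{r-1}c_ju^j$ with $c_j\in\{0,1\}$ are distinct. Each has word length at most $3r$ in $W$. So $W$ is amenable and has exponential growth, and Theorem \ref{thm:jol} shows that $\Lambda$ does not have RD.
\end{proof}

\end{document}
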